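\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{df}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{rmq}{Remark}
\numberwithin{equation}{section}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\SSS}{\mathbb S}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ov}[1]{\overline{#1}}
\DeclareMathOperator{\dv}{div}
\title{Existence of weak solutions for three-dimensional compressible Navier--Stokes equations with viscous heating and no heat conduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
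\maketitle

\noindent{\bf Abstract.} We study a compressible gas that is heated by viscous friction and does not conduct heat. The viscosities are constant, and the pressure is the sum of Boyle's term $\vr\vt$ and a cold part $\vr^\gamma$. On the three-dimensional torus we construct global weak solutions for all finite energy data with entropy bounded below, provided $3/\gamma+6/(1+c_\infty)<1$, where $c_\infty$ is the specific heat at high temperature. The solutions conserve the total energy and satisfy the entropy balance as an equality.

\section{Introduction}

A viscous gas with zero heat conductivity is governed by
\begin{subequations}\label{sys}
\begin{align}
\partial_t\vr+\dv(\vr u)&=0,\label{cont}\\
\partial_t(\vr u)+\dv(\vr u\otimes u)+\nabla p&=\dv\SSS,\label{mom}\\
\partial_t(\vr s)+\dv(\vr su)&=\frac1\vt\,\SSS:\nabla u.\label{ent}
\end{align}
\end{subequations}
Here $\vr$, $u$, $\vt$ are the density, the velocity and the temperature. We work in $(0,T)\times\Omega$, where $\Omega=\R^3/\mathbb Z^3$ and $T>0$ is arbitrary. The stress is Newtonian,
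\[
\SSS=2\mu\DD u+\lambda\dv u\,\mathbb I,\qquad \DD u=\tfrac12(\nabla u+\nabla u^T),\qquad \mu>0,\quad 3\lambda+2\mu>0,
\]
so that $Q:=\SSS:\nabla u\ge c|\DD u|^2$. The pressure, the internal energy and the entropy are
\begin{equation}\label{eos}
p=\vr^\gamma+\vr\vt,\qquad e=\frac{\vr^{\gamma-1}}{\gamma-1}+\int_0^\vt c_v(\tau)\,d\tau,\qquad s=\int_1^\vt\frac{c_v(\tau)}{\tau}\,d\tau-\log\vr.
\end{equation}
The specific heat $c_v$ may be constant. In general we assume that it is smooth and nondecreasing, and that
\begin{equation}\label{cv}
c_v(0)>0,\qquad c_\infty=\lim_{\tau\to\infty}c_v(\tau)<\infty,\qquad\int_1^\infty\frac{c_\infty-c_v(\tau)}{\tau}\,d\tau<\infty.
\end{equation}
For smooth flows with $\vr>0$, (\ref{ent}) is equivalent to
\begin{equation}\label{loc}
\partial_tE+\dv\big((E+p)u-\SSS u\big)=0,\qquad E=\tfrac12\vr|u|^2+\vr e.
\end{equation}

Weak solutions with large data are known in two neighbouring situations. In the first, the right-hand side of (\ref{ent}) is dropped. For constant entropy this is the theory of Lions \cite{Li} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}, recently extended to smaller exponents in \cite{HPZ,LZ}. Transported entropy was treated by Maltese, Mich\'alek, Mucha, Novotn\'y, Pokorn\'y and Zatorska \cite{M}, see also \cite{FKNZ}, and pressures depending on two densities in \cite{VWY,NP}. In the second situation heat conduction is added \cite{Fe,FN,BD,FNS}, and the compactness of the temperature comes from a bound on its gradient.

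Neither mechanism is available for (\ref{sys}). For the ideal gas, global solutions exist near equilibrium \cite{DM} and in one dimension \cite{JL}, while smooth solutions with compactly supported density break down \cite{Xin}. We know of no global existence result for large data in three dimensions with a temperature dependent pressure. This paper provides one.

We start from the idea of \cite{M}. There the entropy is traded for a second density $Z$, which solves the continuity equation and dominates $\vr$ by comparison. We take
\begin{equation}\label{Zdef}
Z=\vr\exp(as),\qquad a=\frac1{1+c_\infty}.
\end{equation}
With heating, $Z$ becomes a supersolution:
\[
\partial_tZ+\dv(Zu)=\frac{aZ}{\vr\vt}\,Q.
\]
It still dominates $\vr$. Moreover, the bound on $\int Z$ controls the dissipation, on which the conserved energy gives no information. Concave entropies of this type and the minimum principle for them go back to \cite{Ha,Ta}.

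The new difficulty is that the source is bounded only in $L^1$. Its concentrations might heat the gas unevenly on small scales and make the pressure oscillate. We show that they do not. We average the total energy at a scale $r$ and subtract the kinetic energy of the best fitting rigid motion. Where the remainder is bounded, the local Reynolds number is $O(r)$, so the flux of kinetic energy through the scale $r$ disappears as $r\to0$. Hence the weak limit of the internal energy obeys a renormalized balance with no defect. Comparing it with the inequality for the weak limit of $Z$ gives strong convergence. The averaging is that of Duchon and Robert \cite{DR}, and the remainder is a variant of the intrinsic large-scale internal energy of Eyink and Drivas \cite{ED}. Propagating the absence of oscillations along the flow with a merely integrable rate is in the spirit of \cite{LM,BJ}.

Section \ref{s2} contains the definition of weak solutions and the main theorem, and Section \ref{s3} the auxiliary results. The approximate problem is introduced in Section \ref{s4} and solved in Section \ref{s5}. We pass to the limit in Section \ref{s6}, derive the balance of internal energy in Section \ref{s7}, and complete the proof in Section \ref{s8}.

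\section{Weak solutions, existence result}\label{s2}

We use $\vr$ and $H=\vr e$ as state variables. The states with $\vr,\vt>0$ form the convex set
\[
\cO=\Big\{(\vr,H):\ \vr>0,\ H>\frac{\vr^\gamma}{\gamma-1}\Big\}.
\]
By Lemma \ref{thermo} below, $p$ and $Z$ extend continuously to $\Ov\cO$, with $p(0,H)=H/c_\infty$. Where $\vr=0$ we set $\vr s=0$ and $1/\vt=0$. For a fixed $c^\star>0$ let
\[
\cU=\{(\vr,H)\in\Ov\cO:\ \vr\le c^\star Z(\vr,H)\}.
\]
For $\vr>0$ the constraint is a lower bound on $s$. We assume throughout that $\gamma>1$ and
\begin{equation}\label{range}
\frac3\gamma+\frac6{1+c_\infty}<1,
\end{equation}
and we define
\[
\frac1q=\frac{1+a}2,\qquad\frac1{q'}=\frac{1-a}2,\qquad\frac1{q^*}=\frac16+\frac a2,\qquad\beta=\frac23-a-\frac1\gamma,\qquad\frac1k=1-\frac\beta2.
\]
Condition (\ref{range}) says that $\beta>2/q^*$, or equivalently $k>(q^*)'$. It implies $\gamma>3$, $a<1/6$ and $1+\beta<q<2<q'<q^*$. The initial data satisfy
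\begin{equation}\label{data}
(\vr_0,H_0)\in\cU\ \text{a.e.},\qquad\int_\Omega\vr_0>0,\qquad E_0=\tfrac12\vr_0|u_0|^2+H_0\in L^1(\Omega).
\end{equation}
The symbol $\iint$ denotes integration over $(0,T)\times\Omega$, and $L^mL^n$ stands for $L^m(0,T;L^n(\Omega))$. Test functions are smooth on $[0,T]\times\Omega$ and vanish at $t=T$.

\begin{df}\label{def}
A triple $(\vr,u,H)$ is a weak solution of (\ref{sys}) with data (\ref{data}) if $(\vr,H)\in\cU$ a.e., $u\in L^2W^{1,q}$, $E\in L^\infty L^1$, $Q/\vt\in L^1L^1$, and, for all test functions $\varphi$ and $\psi$:
\begin{description}
\item[(i)] $\displaystyle\iint\vr(\partial_t\varphi+u\cdot\nabla\varphi)+\int_\Omega\vr_0\varphi(0)=0$;
\item[(ii)] $\displaystyle\iint\Big(\vr u\cdot\partial_t\psi+(\vr u\otimes u-\SSS):\nabla\psi+p(\vr,H)\dv\psi\Big)+\int_\Omega\vr_0u_0\cdot\psi(0)=0$;
\item[(iii)] $\displaystyle\iint\Big(\vr s(\partial_t\varphi+u\cdot\nabla\varphi)+\frac Q\vt\,\varphi\Big)+\int_\Omega\vr_0s_0\varphi(0)=0$;
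\item[(iv)] $\displaystyle\int_\Omega E(t)=\int_\Omega E_0$ for a.a. $t\in(0,T)$.
\end{description}
\end{df}

The terms in (iii) are integrable, because $as=\log(Z/\vr)$ gives $\vr s^2\le C(\vr+Z)$ on $\cU$. This is the formulation of \cite{FN}, except that (iii) is an equality here and an inequality there.

\begin{thm}\label{main}
Assume (\ref{eos}), (\ref{cv}) and (\ref{range}). For all data satisfying (\ref{data}) there is a weak solution of (\ref{sys}) in the sense of Definition \ref{def}. It satisfies $H\in L^{1+\beta}((0,T)\times\Omega)$ and
\begin{equation}\label{rens}
\partial_t\big(\vr\Phi(s)\big)+\dv\big(\vr\Phi(s)u\big)=\Phi'(s)\frac Q\vt
\end{equation}
for every $\Phi\in C^1(\R)$ with bounded derivative. If $\vr>0$ a.e. in $(0,\tau)\times\Omega$, then (\ref{loc}) holds there in the sense of distributions.
\end{thm}

\begin{rmq}
After rescaling the density, $\vr^\gamma$ may be replaced by $b\vr^\gamma$ with any $b>0$. Only the high temperature limit of $c_v$ enters (\ref{range}), and every $c_\infty>5$ is allowed when $\gamma$ is large. In the rigid rotor and harmonic oscillator model, every gas with at least three atoms per molecule satisfies (\ref{cv}) with $c_\infty\ge6$.
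\end{rmq}

\begin{rmq}
Condition (\ref{range}) is what makes the energy flux in (\ref{loc}) integrable. We do not treat $c_\infty\le5$ or the gas without cold pressure. We also cannot exclude the appearance of a vacuum that carries pressure, which is why the unknown is $H$ rather than $\vt$. On such a set Definition \ref{def} constrains $H$ only through (ii) and (iv).
\end{rmq}

\section{Auxiliary results}\label{s3}

A rigid field is a map $y\mapsto b+My$ with $M$ antisymmetric. We use three classical facts.
\begin{description}
\item[Korn.] For $1<m<\infty$ we have $\|\nabla u\|_{L^m(\Omega)}\le C\|\DD u\|_{L^m(\Omega)}$. For every ball $B$ there is a rigid field $V$ with $\|u-V\|_{L^{q^*}(B)}\le C\|\DD u\|_{L^q(B)}$, where $C$ does not depend on $B$.
\item[Aubin--Lions--Simon \cite{Si}.] Let $m>(q^*)'$. A family bounded in $L^2L^m$, with time derivatives bounded in $L^1W^{-4,2}$, is relatively compact in $L^2W^{-1,q'}$.
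\item[DiPerna--Lions \cite{DL}.] If $\vr\in L^\infty L^{q'}$ and $u\in L^1W^{1,q}$ solve (\ref{cont}), then for smooth compactly supported $b$,
\begin{equation}\label{ren}
\partial_tb(\vr)+\dv(b(\vr)u)=\big(b(\vr)-\vr b'(\vr)\big)\dv u,\qquad b(\vr)|_{t=0}=b(\vr_0).
\end{equation}
\end{description}

\subsection{Thermodynamic functions}

Put $W=1/\partial_HZ$ and $\cU_K=\cU\cap\{\vr\ge1/K,\ H\le K\}$.

\begin{lm}\label{thermo}
The functions $p$ and $Z$ are smooth in $\cO$ and continuous on $\Ov\cO$, with $p(0,H)=H/c_\infty$. Moreover,
\begin{gather}
cH\le p\le CH,\qquad Z\le C(1+H),\qquad H\le C\big(\vr^\gamma+Z^{1/(1-a)}\big),\label{t1}\\
\vr\,\partial_\vr Z+(H+p)\,\partial_HZ=Z,\qquad W=\frac{\vr\vt}{aZ}\le CH^a,\label{t2}\\
-D^2Z(\xi,\xi)\ge\frac{\gamma\vr^{\gamma-2}}{W}\,\xi_1^2+\frac{(DZ\cdot\xi)^2}{c_\infty Z}\qquad(\xi\in\R^2).\label{t3}
\end{gather}
The set $\cU$ is closed and convex, $W$ is continuous on $\cU$, and $\cU_K$ is compact in $\cO$. The map $(\vr,H)\mapsto(\vr,Z)$ is continuous, injective and proper on $\cU$. If $\nu$ is a probability measure on $\cU$ with barycentre $\xi\in\cU_K$, then
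\begin{equation}\label{gap}
\Big|\int p\,d\nu-p(\xi)\Big|+\Big|\int W\,d\nu-W(\xi)\Big|\le C_K\Big(Z(\xi)-\int Z\,d\nu\Big).
\end{equation}
\end{lm}

\begin{proof}
Let $G=H-\vr^\gamma/(\gamma-1)$, so that $c_v(0)\vr\vt\le G\le c_\infty\vr\vt$. We have
\[
Z=Y^{1-a},\qquad Y=\vr F(\vt),\qquad F(\vt)=\exp\Big(\frac1{c_\infty}\int_1^\vt\frac{c_v(\tau)}\tau\,d\tau\Big).
\]
By (\ref{cv}), $F(\vt)/\vt$ is nonincreasing and tends to some $L>0$. Hence $L\vr\vt\le Y\le\vr+\vr\vt$. Both $\vr\vt$ and $Y$ are homogeneous of degree one in $(\vr,G)$. They extend continuously to the closed quadrant, with values $G/c_\infty$ and $LG/c_\infty$ at $\vr=0$, and value $0$ at $G=0$. This gives (\ref{t1}). Gibbs' relation $\vt\,ds=de+p\,d(1/\vr)$ and the lower bound on $Y$ give (\ref{t2}).

The derivative $\partial_GY=F/(c_\infty\vt)$ is positive and nonincreasing in $G$. By homogeneity, $Y$ is concave in $(\vr,G)$. In the variables $(\vr,H)$ we therefore have $-D^2Y(\xi,\xi)\ge\gamma\vr^{\gamma-2}\xi_1^2\,\partial_GY$, and the chain rule gives (\ref{t3}). The topological statements follow.

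By (\ref{t3}), $D^2Z$ is negative definite in $\cO$. Using concavity along rays we obtain, for $\xi\in\cU_K$ and $\xi'\in\cU$,
\[
Z(\xi)+DZ(\xi)\cdot(\xi'-\xi)-Z(\xi')\ge c_K\min\{|\xi'-\xi|^2,|\xi'-\xi|\}.
\]
The functions $p$ and $W$ are smooth in $\cO$ and grow at most linearly. Their Taylor remainders at $\xi$ are thus bounded by $C_K$ times the same minimum. Integration in $\xi'$ yields (\ref{gap}).
\end{proof}

\subsection{Local rigid motions}

Let $\omega(y)=c\exp(-\sqrt{1+|y|^2})$ with $\int_{\R^3}\omega=1$, and $\omega_r=r^{-3}\omega(\cdot/r)$ for $0<r\le1$. Functions on $\Omega$ are extended periodically. At a point $x$ we write
\[
\av f=\int_{\R^3}\omega_r(x-y)f(y)\,dy,\qquad\cD[f]=\int_{\R^3}\nabla\omega_r(x-y)\cdot f(y)\,dy,
\]
where $f$ may also depend on $x$. Since $|\nabla\omega|\le\omega$, we have $|\cD[f]|\le\av{|f|}/r$.

Let $(\vr,H)\in\Ov\cO$ a.e., $H\in L^{1+\beta}(\Omega)$ and $u\in W^{1,q}(\Omega)$. If $\av\vr>0$, let $V$ be the rigid field that minimizes $\av{\vr|u-V|^2}$, and set
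\begin{gather*}
w=u-V,\qquad\tilde w=w-\av w,\qquad\cH=\av{H+\tfrac12\vr|w|^2},\\
d^2=r^{-3}\int_{\R^3}\omega\Big(\frac{x-y}r\Big)^{1/6}(1+H)^{-a}|\DD u|^2\,dy.
\end{gather*}

\begin{lm}\label{rigid}
{\rm(i)} If $\av\vr\ge1/K$ and $\cH\le K$, then
\begin{equation}\label{r1}
\av{|\DD u|^q}^{1/q}+\frac1r\av{|w|^{q^*}}^{1/q^*}\le C_Kd,\qquad|\nabla V|\le C_K\big(d+\av{|\nabla u|}\big).
\end{equation}
{\rm(ii)} Let $f$ be a scalar and $\mathbb T$ a symmetric tensor, both in $L^{1+\beta}(\Omega)$. For a.a. $x$ with $\vr(x)>0$, as $r\to0$,
\[
\cH\to H(x),\qquad\cD[f\tilde w]\to(f\dv u)(x),\qquad\cD[\mathbb Tw]\to(\mathbb T:\nabla u)(x).
\]
\end{lm}

\begin{proof}
(i) By scaling, take $r=1$ and $x=0$. Let $\sigma=a/2+1/12$, so that $\sigma<1/q^*$. H\"older's inequality gives
\[
\|\omega^\sigma\DD u\|_{L^q(\R^3)}\le\av{1+H}^{a/2}d\le C_Kd.
\]
This bounds the first term in (\ref{r1}). On the ball $B_j$ of radius $j\in\mathbb N$, Korn's inequality gives a rigid field $V_j$ with $\|u-V_j\|_{L^{q^*}(B_j)}\le C_Ke^{\sigma j}d$. Comparing $V_j$ with $V_1$ on $B_1$, we get $\|u-V_1\|_{L^{q^*}(B_j)}\le C_Kj^2e^{\sigma j}d$. Summation over $j$ yields $\av{|u-V_1|^{q^*}}^{1/q^*}\le C_Kd$.

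The densities with $\av\vr\ge1/K$ and $\av{\vr^\gamma}\le(\gamma-1)K$ form a weakly compact set in $L^\gamma(\omega\,dy)$, and a nonzero rigid field vanishes at most on a line. Hence the norms $\av{\vr|\cdot|^2}^{1/2}$ are uniformly equivalent on the space of rigid fields. Since $V$ is an orthogonal projection and $1/\gamma+2/q^*<1$,
\[
\av{\vr|V-V_1|^2}\le\av{\vr|u-V_1|^2}\le C_Kd^2.
\]
The bound on $w$ follows. The bound on $\nabla V$ is obtained by testing $\nabla V=\nabla u-\nabla w$ with a bump function.

(ii) For a.a. $x$, the functions $(u(x+ry)-u(x))/r$ converge to $\nabla u(x)y$ in $L^{q^*}(\omega\,dy)$. On balls this is the $L^{q^*}$-differentiability of Sobolev functions \cite[Section 6.1]{EG}, and the tails are controlled by the maximal function of $|\nabla u|^q$ at $x$. In the same way $\vr(x+ry)\to\vr(x)$ in $L^\gamma(\omega\,dy)$, and $H$, $f$, $\mathbb T$ converge to their values at $x$ in $L^{1+\beta}(\omega\,dy)$. As $\omega$ is radial, the projection of $y\mapsto\nabla u(x)y$ on the rigid fields is its antisymmetric part. Therefore $w(x+ry)/r\to\DD u(x)y$ in $L^{q^*}(\omega\,dy)$. The claims follow, because $1+\beta>(q^*)'$.
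\end{proof}

\section{Approximation}\label{s4}

Let $J$ be the convolution in $x$ with an even nonnegative mollifier of radius $\ell$, and put $v=Ju$. For $\ep,\ell\in(0,1)$ we consider
\begin{subequations}\label{app}
\begin{align}
\partial_t\vr+\dv(\vr v)&=\ep\Delta\vr,\label{a1}\\
\partial_t(\vr u)+\dv(\vr u\otimes v)+\nabla Jp&=\dv\SSS+\ep\Delta(\vr u),\label{a2}\\
\partial_tH+\dv(Hv)+p\dv v&=\ep\Delta H+Q+\ep\vr|\nabla u|^2,\label{a3}
\end{align}
\end{subequations}
where $p=p(\vr,H)$ and the $i$-th component of $\dv(\vr u\otimes v)$ is $\dv(\vr u_iv)$.

Fix $H_1$ with $(1,H_1)\in\cU$. The initial value of $(\vr,\vr u,H)$ is $(1-\ep)$ times the mollification of $(\vr_0,\vr_0u_0,H_0)$ at scale $\ep$, plus $\ep(1,0,H_1)$. By convexity the initial states lie in $\cU\cap\cO$. The data converge in $L^1(\Omega)$ as $\ep\to0$. So do the initial values of $Z$ and $E$: they converge a.e., and they are dominated by means of (\ref{t1}) and Jensen's inequality.

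\begin{prop}\label{papp}
For every $\ep\in(0,1)$ there is $\ell\in(0,\ep)$ such that (\ref{app}) has a smooth solution on $[0,T]$ with $(\vr,H)\in\cU\cap\cO$. The integral of $E$ is constant in time, and
\begin{equation}\label{Zeq}
\partial_tZ+\dv(Zv)-\ep\Delta Z=\Sigma\ge Q/W.
\end{equation}
With $C$ independent of $\ep$,
\begin{gather}
\iint\Big(\Sigma+\ep\frac{|\nabla\vr|^2}\vr+\ep\frac{|\nabla Z|^2}Z\Big)+\|u\|_{L^2W^{1,q}}\le C,\label{e1}\\
\|H\|_{L^{1+\beta}L^{1+\beta}}+\|E\|_{L^2L^k}\le C.\label{e2}
\end{gather}
\end{prop}

\section{Existence for the approximate problem: proof of Proposition \ref{papp}}\label{s5}

\subsection{Basic estimates and global existence}

In the unknowns $(\vr,u,H)$, system (\ref{app}) is strongly parabolic with block diagonal principal part. It has a local smooth solution with $(\vr,H)\in\cO$. Multiplying (\ref{a2}) by $u$ and adding (\ref{a3}), we find for smooth $\varphi=\varphi(x)$
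\begin{equation}\label{Eeq}
\frac d{dt}\int_\Omega\varphi E=\int_\Omega(Ev+uJp-\SSS u)\cdot\nabla\varphi+\ep\int_\Omega E\Delta\varphi+\int_\Omega\dv u\,\big(\varphi Jp-J(\varphi p)\big).
\end{equation}
The choice $\varphi=1$ shows that the energy is conserved. By (\ref{t2}) and (\ref{t3}), equation (\ref{Zeq}) holds with
\begin{equation}\label{Sig}
\Sigma\ge\frac1W\big(Q+\ep\gamma\vr^{\gamma-2}|\nabla\vr|^2\big)+\frac\ep{c_\infty}\frac{|\nabla Z|^2}Z.
\end{equation}
As in \cite{M}, the comparison principle for $c^\star Z-\vr$ shows that $(\vr,H)\in\cU$. Integrating (\ref{Zeq}) and using $Z\le C(1+H)$, we get $\iint\Sigma\le C$. Hence
\begin{equation}\label{wd}
\iint H^{-a}|\DD u|^2\le C,\qquad\|\DD u\|_{L^q}^2\le\|H\|_{L^1}^a\int_\Omega H^{-a}|\DD u|^2.
\end{equation}
Korn's inequality bounds $\nabla u$ in $L^2L^q$. The mean of $u$ is then controlled by $\int\vr u$, the mass and $\|\vr\|_{L^\gamma}$. Testing (\ref{a1}) with $\log\vr$ and using $\gamma>q'$ completes (\ref{e1}). These bounds are also independent of $\ell$.

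Now fix $\ep$ and $\ell$. Since $\dv v\in L^1L^\infty$, the density stays between two positive constants. Thus $u\in L^\infty L^2$, and all space derivatives of $v$ and $Jp$ are bounded. Linear parabolic estimates bound all derivatives of $\vr$, and then of $u$. Since $p\le CH$, the maximum principle bounds $H$. The states therefore remain in some $\cU_K$, and (\ref{a3}) bounds all derivatives of $H$. So the solution exists on $[0,T]$.

\subsection{Higher integrability of the internal energy}

Put
\[
A=1+H,\qquad N=\iint A^{1+\beta},\qquad\kappa=\frac16+\frac1{2\gamma},\qquad\alpha=\beta+\kappa=\frac{1+\beta-a}2.
\]
Then $\kappa<1/3<\beta$ and $\alpha<1$. Let $\cL=\partial_t+v\cdot\nabla-\ep\Delta$. Equation (\ref{a3}) reads
\[
\cL A=\tilde Q-(H+p)\dv v,\qquad\tilde Q=Q+\ep\vr|\nabla u|^2.
\]

\emph{Step 1.} Let $1/m=1-\alpha/(1+\beta)=1/2+a/(2+2\beta)$. By (\ref{wd}) and Korn's inequality, $\|\nabla v\|_{L^mL^m}\le CN^{a/(2+2\beta)}$. Hence $\iint A^\alpha|\dv v|\le CN^{1/2}$. Integrating the equation for $\cL A^\alpha$, we obtain
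\begin{equation}\label{h1}
\iint\Big(A^\alpha|\dv v|+A^{\alpha-1}\tilde Q+\ep A^{\alpha-2}|\nabla A|^2\Big)\le C(1+N^{1/2}).
\end{equation}

\emph{Step 2.} We use the potential $\phi=\Delta^{-1}\dv(\vr u)$, with zero mean, as in \cite{Li,De}. By (\ref{a2}),
\[
\cL\phi=h-Jp,\qquad h=(2\mu+\lambda)\dv u+v\cdot\nabla\phi-\Delta^{-1}\dv\dv(\vr u\otimes v)+\int_\Omega p.
\]
The momentum, and hence $\nabla\phi$, is bounded in $L^\infty L^{k_1}\cap L^2L^{k_2}$, where
\[
\frac1{k_1}=\frac12+\frac1{2\gamma}=\frac13+\kappa,\qquad\frac1{k_2}=\frac1\gamma+\frac1{q^*}=\frac1{k_1}-\frac\beta2.
\]
Products of such functions with $u$ or $v$ are bounded in $L^2L^k\cap L^1L^{1/(1-\beta)}$, and so in $L^{1+\beta}L^{1+\beta}$. For $n=(1+\beta)/\kappa$, interpolation bounds $\nabla\phi$ in $L^nL^{k_3}$ with $1/k_3=1/3+1/n$. Finally, $2/k_2+\beta-\kappa=2/3+\kappa<1$. Together with Sobolev's inequality, these facts give
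\begin{equation}\label{h2}
\iint\Big(|h|^{1+\beta}+|\phi|^{(1+\beta)/\kappa}+A^{\beta-\kappa}|\nabla\phi|^2\Big)\le C.
\end{equation}

\emph{Step 3.} Let $\Psi(A,\phi)=A^\alpha\arctan(\phi/A^\kappa)$. Then $0<\Psi_\phi\le A^\beta$, and $\Psi_\phi\ge A^\beta/2$ if $|\phi|\le A^\kappa$. Also,
\[
|\Psi|+A|\Psi_A|+A^2|\Psi_{AA}|+A^{1+\kappa}|\Psi_{A\phi}|+A^{2\kappa}|\Psi_{\phi\phi}|\le CA^\alpha.
\]
We integrate the chain rule for $\cL\Psi$ over $(0,T)\times\Omega$. By (\ref{h1}) and (\ref{h2}),
\[
\iint\Psi_\phi\,Jp\le C+\iint A^\beta|h|+C\iint\Big(A^\alpha|\dv v|+A^{\alpha-1}\tilde Q+\ep A^{\alpha-2}|\nabla A|^2+\ep A^{\beta-\kappa}|\nabla\phi|^2\Big),
\]
and the right-hand side is at most $C(1+N^{1/2})$. Next, $Jp\ge c(JA-1)$ and $A^{1+\beta}\le2\Psi_\phi A+|\phi|^{(1+\beta)/\kappa}$. Consequently
\begin{equation}\label{h3}
N\le C(1+N^{1/2})+CN^{\beta/(1+\beta)}\|A-JA\|_{L^{1+\beta}L^{1+\beta}},
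\end{equation}
with $C$ independent of $\ep$ and $\ell$.

\emph{Step 4.} Fix $\ep$. The bounds in this step may depend on $\ep$, but not on $\ell$. By (\ref{Sig}), arguing as in (\ref{wd}), $\vr^{\gamma/2}$ is bounded in $L^2W^{1,q}$ and $Z^{1/2}$ in $L^2W^{1,2}$. Sobolev's inequality and interpolation with the energy bound show that $\vr^\gamma$ and $Z^{1/(1-a)}$ are bounded in $L^{5/3-a}((0,T)\times\Omega)$. By (\ref{t1}), so is $A$.

Since $5/3-a>1+\beta$, the number $N$ is bounded, and (\ref{h1}) bounds $A^{\alpha/2}$ in $L^2W^{1,2}$. Thus $A(t,x+y)-A(t,x)\to0$ as $y\to0$, uniformly in $\ell$, first in measure and then in $L^{1+\beta}$. We can therefore choose $\ell<\ep$ so that the norm in (\ref{h3}) is at most $1$.

With this choice $N\le C$, uniformly in $\ep$. Interpolation with $L^\infty L^1$ bounds $H$ in $L^2L^k$, and the kinetic energy was estimated in Step 2. This proves (\ref{e2}) and Proposition \ref{papp}.

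\section{Limit passage based on the a priori estimates}\label{s6}

We attach the index $\ep$ to the solutions of Proposition \ref{papp} and let $\ep\to0$ along a subsequence. Then
\[
\vr_\ep\to\vr\ \text{in }C_w([0,T];L^\gamma),\qquad H_\ep\rightharpoonup H\ \text{in }L^{1+\beta}L^{1+\beta},\qquad u_\ep,v_\ep\rightharpoonup u\ \text{in }L^2W^{1,q}.
\]
The pairs $(\vr_\ep,H_\ep)$ generate a Young measure $\nu_{t,x}$ on $\cU$ with barycentre $(\vr,H)\in\cU$. If $f\in C(\cU)$ and $|f|\le C(1+H)$, then $f_\ep=f(\vr_\ep,H_\ep)$ converges weakly to $\Ov f=\int f\,d\nu_{t,x}$.

\subsection{Products}

We claim that for every such $f$,
\begin{equation}\label{tc}
f_\ep\to\Ov f\quad\text{in }L^2W^{-1,q'}.
\end{equation}
If $f$ is a smooth compactly supported function of $(\vr,Z)$, then (\ref{a1}), (\ref{Zeq}) and (\ref{e1}) bound $\cL f_\ep$ in $L^1L^1$, and the Aubin--Lions--Simon lemma applies. By Lemma \ref{thermo}, these functions approximate uniformly every compactly supported $f\in C(\cU)$. For the remaining tail we use $L^{(q^*)'}\subset W^{-1,q'}$ and H\"older's inequality:
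\[
\|H_\ep1_{\{H_\ep>M\}}\|^2_{L^2L^{(q^*)'}}\le C\iint H_\ep^{1+2/q^*}1_{\{H_\ep>M\}}\le CM^{2/q^*-\beta}.
\]
This proves (\ref{tc}). The last term in (\ref{Eeq}) tends to zero in $L^1(0,T)$, because
\[
\|\varphi Jp_\ep-J(\varphi p_\ep)\|_{L^{q'}}\le C\ell\|Jp_\ep\|_{L^{q'}}\le C\ell^{\frac32(\beta-2/q^*)}\|p_\ep\|_{L^k}.
\]
By (\ref{a2}), (\ref{Eeq}) and (\ref{e2}), the Aubin--Lions--Simon lemma also applies to $\vr_\ep u_\ep$ and $E_\ep$.

If $g_\ep\to g$ in $L^2W^{-1,q'}$, then $\int_\Omega\varphi g_\ep u_\ep$ and $\int_\Omega\varphi g_\ep v_\ep$ converge to $\int_\Omega\varphi gu$ weakly in $L^1(0,T)$. Thus $\vr_\ep u_\ep\to\vr u$ and $E_\ep\to E=\frac12\vr|u|^2+H$ in $L^2W^{-1,q'}$. We obtain items (i) and (iv) of Definition \ref{def}, and item (ii) with $\Ov p$ in place of $p(\vr,H)$. Moreover,
\begin{equation}\label{Elim}
\frac d{dt}\int_\Omega\varphi E_\ep+\int_\Omega\SSS_\ep u_\ep\cdot\nabla\varphi\rightharpoonup\int_\Omega(E+\Ov p)u\cdot\nabla\varphi\quad\text{weakly in }L^1(0,T).
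\end{equation}

The functions $|u_\ep|^2$ are bounded in $L^1W^{1,m}$ with $1/m=2/3+a$, and $W^{1,m}$ is compactly embedded in $L^{\gamma'}$. Hence $\iint(\vr_\ep-\vr)|u_\ep|^2\to0$, and so $\iint\vr|u_\ep-u|^2\to0$. Since $2<q'<q^*$, interpolation gives
\begin{equation}\label{us}
1_{\{\vr\ge c\}}(u_\ep-u)\to0\quad\text{in }L^2L^{q'}\qquad\text{for every }c>0.
\end{equation}

\subsection{The production of $Z$}

From now on $\SSS$ and $Q$ refer to the limit velocity. Put $\varsigma=Q/\Ov W$, with $\varsigma=0$ where $Q=0$. If $\psi_\ep\ge0$ are uniformly bounded and converge to $\psi$ in measure, then
\begin{equation}\label{lsc}
\liminf_{\ep\to0}\iint\psi_\ep\frac{Q_\ep}{W_\ep}\ge\iint\psi\varsigma.
\end{equation}
Indeed, let $g=\min\{M,1/\Ov W\}1_{\{|\nabla u|\le M\}}$. Then $Q_\ep/W_\ep\ge2g\,\SSS_\ep:\nabla u-g^2W_\ep Q$. The right-hand side converges weakly in $L^1$ to $(2g-g^2\Ov W)Q\ge gQ$, and we let $M\to\infty$. In particular, by (\ref{t2}) and Jensen's inequality,
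\begin{equation}\label{sig}
\varsigma\in L^1((0,T)\times\Omega),\qquad Q\le CH^a\varsigma.
\end{equation}

\section{Renormalized balance of the internal energy}\label{s7}

For a function $B=B(\vr,H,z)$, evaluated at $z=\Ov Z$, we write
\begin{equation}\label{dot}
\dot B=-\vr B_\vr\dv u+B_H\big(Q-(H+\Ov p)\dv u\big)+B_z\big(\varsigma-\Ov Z\dv u\big).
\end{equation}
The next result is the main step. Its point is that $\dot B$ contains the dissipation $Q$ of the limit velocity and no defect measure.

\begin{prop}\label{key}
Let $B\in C^1(\cO\times\R)$ vanish for $\vr\le1/K$ and for $H\ge K$, and let $B_z\le0$. Set $B=0$ at $\vr=0$, and $B_0=B(\vr_0,H_0,Z(\vr_0,H_0))$. Then for all test functions $\varphi\ge0$,
\begin{equation}\label{keyeq}
-\iint B\big(\partial_t\varphi+\dv(\varphi u)\big)-\int_\Omega B_0\varphi(0)\le\iint\varphi\dot B.
\end{equation}
If $B$ does not depend on $z$, equality holds.
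\end{prop}

\begin{proof}
The last claim follows by applying (\ref{keyeq}) to $\pm B$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Put $b(\vr)=\chi(4K\vr)$. In the notation of Lemma \ref{rigid}, define
\[
X=\big(\av\vr,\ \cH,\ \av{\Ov Z},\ \av{b(\vr)}\big),\qquad X_\ep=\big(\av{\vr_\ep},\ \cH_\ep,\ \av{Z_\ep},\ \av{b(\vr)}\big).
\]
The fourth component involves the limit density in both cases. For $\delta>0$ let
\[
F(X)=B(X_1,X_2,X_3)\,\chi(X_4/\delta),\qquad F_i=\partial F/\partial X_i.
\]
The set $\cU$ is convex and stable under increase of $H$. So wherever $F$ or its gradient is nonzero, the first two arguments lie in $\cU_K$, the third is bounded, and (\ref{r1}) applies.

\emph{Step 1: the limit $\ep\to0$ for fixed $r$.} Let $\mathbb T=\SSS-\Ov p\,\mathbb I$ and $\eta=H+\frac12\vr|w|^2$, and set
\begin{align*}
X_1'&=-\cD[\vr u],&X_2'&=\cD[\mathbb Tw-\eta u]+R,\qquad R=\tfrac12\av{\vr w\cdot\nabla|V|^2},\\
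X_3'&=-\cD[\Ov Zu]+\av\varsigma,&X_4'&=-\cD[b(\vr)u]+\av{(b(\vr)-\vr b'(\vr))\dv u}.
\end{align*}
We claim that, with $C$ independent of $r$ and $\delta$,
\begin{equation}\label{st1}
-\iint F(X)\partial_t\varphi-\int_\Omega F(X(0))\varphi(0)\le\iint\varphi\sum_iF_i(X)X_i'+C\delta^{1/3-a},
\end{equation}
where $X(0)$ is computed from the initial data.

Fix $x$ and apply the chain rule in $t$ to $F(X_\ep)$. We have $\cH_\ep=\av{E_\ep}-\mathcal K_\ep$, where
\[
\mathcal K_\ep=\max_{V\text{ rigid}}\av{\vr_\ep u_\ep\cdot V-\tfrac12\vr_\ep|V|^2}.
\]
Where $\av{\vr_\ep}\ge1/(2K)$, both $\mathcal K_\ep$ and the maximizer $V_\ep$ are smooth functions of finitely many moments of $\vr_\ep$ and $\vr_\ep u_\ep$ against $\omega_r(x-\cdot)$. These moments converge uniformly in $t$, and their time derivatives converge weakly in $L^1(0,T)$, by Section \ref{s6}. Also $\av{E_\ep}$ and $\av{Z_\ep}$ converge in $L^2(0,T)$. Therefore $F_i(X_\ep)$, and its products with polynomials in the coefficients of $V_\ep$, converge boundedly in measure.

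The contributions of $X_1$ and $X_4$ now pass to the limit by (\ref{a1}) and (\ref{ren}). That of $X_3$ gives an inequality by (\ref{Zeq}), (\ref{lsc}) and $F_3\le0$. For $X_2$ we use (\ref{Elim}), and we differentiate $\mathcal K_\ep$ with $V_\ep$ frozen, since it is a maximizer. In the limit, the continuity and momentum equations and $\DD V=0$ give
\[
\partial_t\mathcal K=\cD\big[\mathbb TV-(\vr u\cdot V-\tfrac12\vr|V|^2)u\big]-R.
\]
Here we also used $V\cdot\nabla|V|^2=0$. Since $X_2'=\cD[\mathbb Tu-Eu]-\partial_t\mathcal K$, it only remains to compare $F_2(X_\ep)\cD[\SSS_\ep u_\ep]$ with $F_2(X)\cD[\SSS u]$. Write
\[
\SSS_\ep u_\ep=\SSS_\ep V_\ep+(1-b(\vr))\SSS_\ep w_\ep+b(\vr)\SSS_\ep w_\ep.
\]
The contributions of the first two terms converge to the corresponding ones for $\SSS u$, by (\ref{us}). For the third, note that $1-1/q-1/q^*=1/3-a$, and that $\av{b(\vr)}\le2\delta$ wherever $F_2\ne0$. Hence (\ref{r1}) gives
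\[
\big|F_2(X_\ep)\cD[b(\vr)\SSS_\ep w_\ep]\big|\le C\delta^{1/3-a}d_\ep^2.
\]
The same bound holds for the limit functions. By (\ref{wd}) and (\ref{sig}), $\iint(d_\ep^2+d^2)\le C$ uniformly in $r$. For fixed $r$ all other terms are bounded in $L^1(0,T)$ uniformly in $x$, so we may integrate in $x$. This proves (\ref{st1}).

\emph{Step 2: transport by the averaged velocity.} Let $U=\av u$. We add to (\ref{st1}) the identity
\[
-\iint F(X)\dv(\varphi U)=\iint\varphi\sum_iF_i(X)\,U\cdot\nabla X_i.
\]
As $V$ is a minimizer, $U\cdot\nabla X_2=\cD[\eta\,U(x)]$. Moreover,
\[
u(y)-U(x)=\tilde w(y)+V(y)-V(x),
\]
and $V(y)-V(x)$ is orthogonal to $\nabla\omega_r(x-y)$. So the quantities $Y_i=X_i'+U\cdot\nabla X_i$ are
\begin{align*}
Y_1&=-\cD[\vr\tilde w],&Y_2&=\cD[\mathbb Tw]-\cD[H\tilde w]-\tfrac12\cD[\vr|w|^2\tilde w]+R,\\
Y_3&=-\cD[\Ov Z\tilde w]+\av\varsigma,&Y_4&=-\cD[b(\vr)\tilde w]+\av{(b(\vr)-\vr b'(\vr))\dv u},
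\end{align*}
and
\begin{equation}\label{st2}
-\iint F(X)\big(\partial_t\varphi+\dv(\varphi U)\big)-\int_\Omega F(X(0))\varphi(0)\le\iint\varphi\sum_iF_i(X)Y_i+C\delta^{1/3-a}.
\end{equation}

\emph{Step 3: the limit $r\to0$.} The following bounds hold where $X_1\ge1/K$ and $X_2\le K$. There $\av{\vr|w|^2}\le2K$. Since $1/\gamma+4/q^*\le1$, (\ref{r1}) gives
\[
\big|\cD[\vr|w|^2\tilde w]\big|\le\frac1r\av{\vr|w|^2}^{1/2}\av{\vr|w|^2|\tilde w|^2}^{1/2}\le Crd^2.
\]
We have $\av{\vr w}=0$, and $\nabla|V|^2$ is affine with slope $O(|\nabla V|^2)$. Therefore
\[
|R|\le Cr|\nabla V|^2\le Cr\big(d^2+\av{|\nabla u|}^2\big).
\]
By Young's inequality, $\iint\av{|\nabla u|}^2\le Cr^{-3a}\|\nabla u\|^2_{L^2L^q}$. As $3a<1$, the contributions of the cubic term and of $R$ tend to zero in $L^1$.

Next, $|\cD[\SSS w]|\le Cd^2$. Each of the functions $f=\vr$, $H$, $\Ov p$, $\Ov Z$, $b(\vr)$ is bounded by $CA$, where $A=1+H$. For these,
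\[
|\cD[fw]|+|\cD[f\tilde w]|\le\frac Cr\av{A^{1+2/q^*}}^{1/2}\av A^{1/2-1/q^*}\av{|w|^{q^*}}^{1/q^*}\le C\big(\av{A^{1+\beta}}+d^2\big).
\]
Both $d^2$ and $\av{A^{1+\beta}}$ are mollifications of fixed integrable functions. Hence $F_i(X)Y_i$ is uniformly integrable as $r\to0$, and it suffices to identify its pointwise limit.

At a.a. points with $\vr<1/K$, the function $F$ and its gradient vanish for small $r$. At a.a. other points, Lemma \ref{rigid}(ii) gives $X\to(\vr,H,\Ov Z,0)$ and
\[
Y_1\to-\vr\dv u,\qquad Y_2\to Q-(H+\Ov p)\dv u,\qquad Y_3\to\varsigma-\Ov Z\dv u.
\]
There $\chi(X_4/\delta)=1$ and $F_4(X)=0$ for small $r$. Thus $\sum_iF_i(X)Y_i\to\dot B$ in $L^1$. Also $F(X)\to B$ boundedly a.e., and $U\to u$ in $L^2W^{1,q}$. Finally,
\[
0\le\cH(0)-\av{H_0}\le\tfrac12\av{\vr_0|u_0-u_0(x)|^2}\to0
\]
for a.a. $x$ with $\vr_0(x)>0$, so $F(X(0))\to B_0$ boundedly a.e. Letting $r\to0$ and then $\delta\to0$ in (\ref{st2}), we obtain (\ref{keyeq}).
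\end{proof}

\section{Identification of the limit. Proof of Theorem \ref{main}}\label{s8}

We use the cut-off $\zeta_K=\chi(2H/K)\big(1-\chi(K\vr)\big)$, which increases to $1$ on $\{\vr>0\}$ as $K\to\infty$. By (\ref{dot}),
\[
\vr|\dot\zeta_K|\le C\vr|\dv u|\,1_{\{\vr\le2/K\}\cup\{H\ge K/2\}}+C\frac{\vr Q}H\,1_{\{H\ge K/2\}}.
\]
Now $\vr\dv u\in L^1L^1$, and $\vr Q/H\le CH^{1/\gamma+a-1}\varsigma$ by (\ref{sig}). Hence
\begin{equation}\label{cut}
\iint\vr|\dot\zeta_K|\to0\qquad\text{as }K\to\infty.
\end{equation}
For $B=\vr\zeta_K\Theta$, inequality (\ref{keyeq}) is the weak form of
\begin{equation}\label{prod}
\partial_tB+\dv(Bu)\le\vr\zeta_K\dot\Theta+\vr\Theta\dot\zeta_K.
\end{equation}

\subsection{The pressure}

Let $\Xi=Z(\vr,H)-\Ov Z$. By concavity $\Xi\ge0$, and the initial value of $\Xi$ in Proposition \ref{key} is zero. With $p$ and $W$ evaluated at $(\vr,H)$, (\ref{t2}) and (\ref{dot}) give
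\[
\dot\Xi=-\Xi\dv u-\frac{\Ov p-p}W\dv u+\frac{\Ov W-W}W\,\varsigma.
\]
Therefore, by (\ref{gap}),
\[
|\dot\Xi|\le C_K\big(|\dv u|+\varsigma\big)\Xi\qquad\text{where }(\vr,H)\in\cU_K.
\]
We take $\Theta=\Xi/(\Xi+\tau)$ with $\tau>0$, extended as an increasing $C^1$ function to $\Xi<0$, and test (\ref{prod}) with $\varphi=T-t$. This yields
\[
\iint\vr\zeta_K\frac\Xi{\Xi+\tau}\le C_KT\iint\big(|\dv u|+\varsigma\big)\frac{\tau\Xi}{(\Xi+\tau)^2}+T\iint\vr|\dot\zeta_K|.
\]
The first term on the right tends to zero as $\tau\to0$, by dominated convergence. Letting then $K\to\infty$ and using (\ref{cut}), we obtain $\Xi=0$ a.e. on $\{\vr>0\}$. By (\ref{gap}),
\begin{equation}\label{id}
\Ov p=p(\vr,H),\qquad\Ov W=W(\vr,H)\qquad\text{a.e. on }\{\vr>0\}.
\end{equation}

Where $\vr=0$, the measure $\nu_{t,x}$ is supported on the half-line $\{0\}\times[0,\infty)$, on which $p=H/c_\infty$ is linear. So $\Ov p=p(\vr,H)$ there as well, and item (ii) of Definition \ref{def} is proved.

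\subsection{The entropy balance}

On $\{\vr>0\}$, (\ref{t2}), (\ref{id}) and $\vr\le c^\star Z$ give
\[
\frac Q\vt=\frac{\vr}{aZ}\,\varsigma\le\frac{c^\star}a\,\varsigma,
\]
so $Q/\vt$ is integrable. Gibbs' relation and (\ref{id}) give $\vr\dot s=Q/\vt$. Let $\Phi\in C^1(\R)$ be bounded with bounded derivative, and take $\Theta=\Phi(s(\vr,H))$. This function does not depend on $z$, so (\ref{prod}) is an equality. By (\ref{cut}), the limit $K\to\infty$ gives (\ref{rens}) with initial value $\vr_0\Phi(s_0)$.

If only $\Phi'$ is bounded, we truncate $\Phi$ and use dominated convergence, with $\vr|s||u|\le\vr s^2+\vr|u|^2$. The choice $\Phi(s)=s$ is item (iii) of Definition \ref{def}.

\subsection{The local energy balance}

Assume that $\vr>0$ a.e. in $(0,\tau)\times\Omega$, and let $g_c(t)=\int_\Omega\chi(\vr/c)$ for $c>0$. By (\ref{ren}), $|g_c'|\le C\|\dv u\|_{L^1}$ with $C$ independent of $c$. The functions $g_c$ are thus equicontinuous. They tend to zero a.e. as $c\to0$, and hence uniformly on $[0,\tau]$. By H\"older's inequality,
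\[
\|1_{\{\vr<c\}}(u_\ep-u)\|_{L^2(0,\tau;L^{q'})}\le C\sup_{[0,\tau]}g_c^{1/3-a}.
\]
Together with (\ref{us}), this gives $u_\ep\to u$ in $L^2(0,\tau;L^{q'})$. So $\SSS_\ep u_\ep\to\SSS u$ in distributions, and (\ref{Elim}) becomes (\ref{loc}). Theorem \ref{main} is proved.

\end{document}
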